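\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\ocal}{\mathcal{O}}
\newcommand{\gcal}{\mathcal{G}}
\newcommand{\xcal}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bX}{\bar{X}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\proofof}[1]{\medskip\refstepcounter{theorem}\noindent
(\textbf{\thetheorem}) \textbf{\textit{Proof of #1}}.\ }

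\begin{document}

\title{Smoothness of regular Fano varieties\\ in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $k$ be an arbitrary field of characteristic $p>0$ and let $X$ be a regular projective variety of dimension $n\geq 1$ over $k$, with dualizing sheaf $\om_X$. (Varieties are integral, but need not be geometrically integral.) We call $X$ \emph{Fano} if $\om_X^{-1}$ is ample and $H^0(X,\ocal_X)=k$. The generic fibre of a Mori fibre space with nonsingular total space is such a variety, and it need not be smooth. For example, if $p\leq n+1$, the hypersurface $\sum_{i=0}^{n+1}t_ix_i^p=0$ over $\mathbb{F}_p(t_0,\dots,t_{n+1})$ is regular, Fano and nowhere smooth. We show that in each dimension this happens for only finitely many $p$. To our knowledge this was open for all $n\geq 3$ (see Remark \ref{history}).

\begin{theorem}\label{main}
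There is an explicit number $p(n)$, depending only on $n$, such that every regular Fano variety of dimension $n$ over a field of characteristic $p>p(n)$ is smooth.

In particular, let $f:\xcal\to B$ be a projective morphism of varieties in characteristic $p>p(n)$, where $n=\dim\xcal-\dim B$. If $\xcal$ is regular, $f_*\ocal_{\xcal}=\ocal_B$ and $\om_{\xcal}^{-1}$ is $f$-ample, then $f$ is smooth over a dense open subset of $B$.
\end{theorem}

We deduce it from two results which hold for every $p$. For an ample line bundle $L$, write $\deg_LV=(L^{\dim V}\cdot V)$, computed over the ground field. Set
\begin{gather*}
\gamma(n)=\bigl(3^n(3n+2)\bigr)^n,\qquad m(n)=(3n^2)^{n+2}\gamma(n),\\
a(n)=(n+1)(m(n)+1)+1 .
\end{gather*}

\begin{theorem}\label{va}
Let $X$ be a regular projective variety of dimension $n$ over $k$, and let $L$ be a line bundle such that $L$ and $L\otimes\om_X^{-1}$ are ample.

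{\rm (a)} $\om_X\otimes L^m$ is very ample for every $m\geq m(n)$.

{\rm (b)} If $p>a(n)^n\deg_LX$, then $X$ is smooth over $k$.
\end{theorem}

\begin{theorem}\label{vol}
There is an explicit number $v(n)$ such that, for every regular Fano variety $X$ of dimension $n$ over $k$, the variety $(X\times_k\bar k)_{\red}$ has degree at most $v(n)$ with respect to $\om_X^{-1}$. If $X$ is geometrically reduced, it embeds in some $\PP^N_k$ with both $N$ and the degree bounded in terms of $n$ alone.
\end{theorem}

None of the constants depends on $[k:k^p]$, that is, on the dimension of the base of the fibration.

\section{Proof of Theorem \ref{va}}

The pair $(X,L)$ descends to a finitely generated subfield of $k$, and the descended variety is regular by faithful flatness. So, for all three theorems, we may assume that $k$ is finitely generated over $\mathbb{F}_p$. In this section $\Omega\supset k$ is an uncountable algebraically closed field, $\pi:\bX=X\times_k\Omega\to X$ is the projection, and $\bar\om=\pi^*\om_X$. The scheme $\bX$ may be nonreduced. Pullbacks and restrictions of $L$ are again written $L$.

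Let $F$ be the absolute Frobenius morphism and put $q=p^e$. If an ideal $J$ is generated by $d\geq1$ elements, the pigeonhole principle gives
\begin{equation}\label{pig}
J^{(r+d-1)q}\subset (J^r)^{[q]}\qquad(r\geq1).
\end{equation}
If $R$ is a regular local ring on which $F$ is finite, then $F^e_*R$ is free over $R$, and $\Hom_R(F^e_*R,R)$ is free of rank one over $F^e_*R$. Hence, for a generator $\phi$ of the latter module, an element $u\in R$ and an ideal $I\subset R$,
\begin{equation}\label{fed}
\phi\bigl(F^e_*(uR)\bigr)\subset I\iff u\in I^{[q]}
\end{equation}
(cf. [Fe]). Since $X$ is regular, duality for $F^e$ gives a surjective trace map $T^e:F^e_*\om_X\to\om_X$, which is such a generator in every local trivialization.

For a closed point $x$ of a projective $\Omega$-scheme with an ample line bundle $L$, the Seshadri constant $\eps(L;x)$ is the infimum of $\deg_LC/\mult_xC$ over the integral curves $C$ through $x$. We need the following standard fact for schemes with arbitrary singularities.

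\begin{lemma}\label{jets}
Let $Z$ be a projective $\Omega$-scheme, $L$ an ample line bundle and $G$ any line bundle on $Z$. Let $y_1,\dots,y_h$ be closed points, not necessarily distinct, let $\fa=\fm_{y_1}\cdots\fm_{y_h}$, and let $0<\delta<\frac1h\min_i\eps(L;y_i)$. Then, for all large $j$ and all $l\leq\delta j$, the map
\[
H^0(Z,G\otimes L^j)\to H^0(Z,G\otimes L^j\otimes\ocal_Z/\fa^l)
\]
is surjective.
\end{lemma}

\begin{proof}
Let $\mu$ be the blow-up of $\fa$, with exceptional divisor $E$, and put $\delta_0=\frac1h\min_i\eps(L;y_i)$. The strict transform of a curve $C$ has intersection number $\sum_i\mult_{y_i}C$ with $E$, and $-E$ is $\mu$-ample. So $\mu^*L-tE$ is nef for $0\leq t\leq\delta_0$. It is ample for small $t>0$, hence for $0<t<\delta_0$. Choose positive integers $a,b$ with $\delta<b/a<\delta_0$. Serre's theorems, applied to the Rees algebra, give $R\mu_*\ocal(-lE)=\fa^l$ for $l\gg0$. By Serre vanishing on the blow-up, $H^1(Z,G\otimes L^{ai+i_0}\otimes\fa^{bi})=0$ for $0\leq i_0<a$ and $i\gg0$. As $bi\geq\delta(ai+i_0)$ for $i\gg0$, the lemma follows.
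\end{proof}

The next proposition is the main estimate. Its hypothesis is a form of the inequality $K_W\leq cL$ which makes sense on any variety.

\begin{proposition}\label{generic}
Let $W$ be a projective variety of dimension $d\geq1$ over $\Omega$, $L$ an ample line bundle and $c$ a positive integer. Assume that for all large $e$ there is a nonzero $\ocal_W$-linear map $\phi_e:F^e_*\ocal_W\to L^c$. Then, at a very general point $x\in W$,
\[
\eps(L;x)\geq 1/\max\{c,\gamma(d)\}.
\]
\end{proposition}

\begin{proof}
On the smooth locus of $W$, the map $\phi_e$ is a nonzero section of $\om_W^{1-q}\otimes L^{cq}$, and it is a generator as in \eqref{fed} wherever this section does not vanish (cf. [BK, Section 1.3] and the proof of [KM, Proposition 2.1]). Let $x$ be a smooth point at which none of these sections vanishes, and put $\eps=\eps(L;x)$. We may assume that $\eps<1/c$. Let $N$ be the least integer greater than $d/\eps$, so that
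\[
N>c,\qquad d<N\eps<d+1 .
\]
It suffices to show that $N\leq\gamma(d)$.

Put $t_0=d+1$ and $t_{i+1}=3t_i+d$; then $(2t_d)^d\leq\gamma(d)$. Call $s\in H^0(W,L^j)$, $j\geq1$, a section \emph{of level $i$} if $\ord_xs\geq t_ij/N$. Let $Z_i$ be the common zero set of all sections of level $i$, so that $Z_0\subset Z_1\subset\cdots$. There is a curve $C$ through $x$ with $\deg_LC<\frac{d+1}{N}\mult_xC$, and such a curve lies in $Z_0$.

Let $V\subset Z_i$ be a subvariety through $x$, and let $\ord_V$ be the order function of the regular local ring $\ocal_{W,V}$. We claim that
\begin{equation}\label{claim}
\ord_Vs\geq j/N\quad\text{for every $s\in H^0(W,L^j)$ of level $i+1$.}
\end{equation}
(If $V=W$, this means that $s=0$.) Take $q$ large, $l=\lceil qN/j\rceil$ and $u=s^l$. Since $N\eps>d$ and $\fm_x^{dq}\subset\fm_x^{[q]}$, Lemma \ref{jets} shows that the sections $v\in H^0(W,L^{2qN-lj})$ surject onto $\ocal_{W,x}/\fm_x^{[q]}$. By Nakayama's lemma they generate $F^e_*\ocal_{W,x}$ over $\ocal_{W,x}$. Hence the ideal $\fj=\phi_e(F^e_*(u\ocal_{W,x}))$ is generated by the global sections $\phi_e(uv)$ of $L^{2N+c}$. Now $u\in\fm_x^{t_{i+1}q}$, so $\fj\subset\fm_x^{3t_i}$ by \eqref{pig} and \eqref{fed}. As $2N+c\leq3N$, the sections $\phi_e(uv)$ have level $i$, and so they vanish on $V$. By \eqref{fed} again, $u\in I_V^{[q]}$ at $x$. Thus $l\ord_Vs\geq q$, and \eqref{claim} follows on letting $q\to\infty$.

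Since $1\leq\dim_xZ_0\leq\dots\leq\dim_xZ_d\leq d$, there is an $i<d$ for which $Z_i$ and $Z_{i+1}$ have a common irreducible component $V\ni x$ of dimension $w\geq1$. Put $r=d-w$, $t=t_{i+1}$ and $(R,\fm)=\ocal_{W,V}$. Finitely many sections of level $i+1$ generate an $\fm$-primary ideal of $R$. After raising them to suitable powers, we may assume that they are sections $f_1,\dots,f_l$ of one very ample line bundle $A=L^{Nj}$. By \eqref{claim}, the $\fm$-primary ideal $\fb$ which they generate lies in $\fm^j$.

Choose $y_0,\dots,y_w\in H^0(W,A)$ without common zero on $V$, and trivialize $A$ by $y_0$. Then $R$ contains the purely transcendental field $E=\Omega(y_1/y_0,\dots,y_w/y_0)$, and
\[
[R/\fm:E]=\deg_AV\geq(Nj)^w.
\]
The ring $R$ is a localization of $\Gamma=\bigcup_hy_0^{-h}H^0(W,A^h)$. The $E$-span of $\Gamma$ in $R/\fb$ is a finite dimensional $E$-subalgebra, so it contains the inverse of each of its elements which is a unit of $R/\fb$. It therefore equals $R/\fb$. Thus $H^0(W,A^{h_0})$ spans $R/\fb$ over $E$ for some $h_0$. Multiplying by monomials in $f_1,\dots,f_l$, we see that $H^0(W,A^{h+h_0})$ spans $R/\fb^h$ over $E$. Hence it also spans the quotient $Q=R/\fm^{jh}$.

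Let $h>h_0$. Take an $E$-basis of $Q$ consisting of such sections, and multiply it by all monomials of degree $h-h_0$ in $y_0,\dots,y_w$. The products are sections of $A^{2h}$ whose images in $Q$ are linearly independent over $\Omega$. On the other hand, by \eqref{claim}, a section of $A^{2h}$ of order at least $2tjh$ at $x$ maps to zero in $Q$. Therefore
\[
(Nj)^w\binom{jh+r-1}{r}\binom{h-h_0+w}{w}\leq\binom{2tjh+d-1}{d}.
\]
Letting $h\to\infty$, we get $N^w\binom dw\leq(2t)^d\leq\gamma(d)$, as required.
\end{proof}

We now record what survives of the trace map on $\bX$.

\begin{proposition}\label{bc}
{\rm (a)} For every subvariety $W\subset\bX$ and every $e$, there is a nonzero $\ocal_{\bX}$-linear map $F^e_*\bar\om\to\bar\om|_W$.

{\rm (b)} Let $y,z\in\bX$ be closed points, possibly equal, at both of which the Seshadri constant of $L$ exceeds $2n/m$. Then $H^0(\bX,\bar\om\otimes L^m)$ surjects onto $\bar\om\otimes L^m\otimes\ocal_{\bX}/\fm_y\fm_z$.
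\end{proposition}

\begin{proof}
The ring $\Lambda=k^{1/q}\otimes_k\Omega$ is Artinian and local, with residue field $\Omega$. For a coherent sheaf $\gcal$ on $X$, the sheaf $F^e_*\gcal$ is a module over $F^e_*k=k^{1/q}$. Since $\Omega$ is perfect, we have isomorphisms of $\ocal_{\bX}$-modules
\begin{equation}\label{lam}
\pi^*F^e_*\gcal\simeq F^e_*\gcal\otimes_{k^{1/q}}\Lambda,\qquad
F^e_*\pi^*\gcal\simeq F^e_*\gcal\otimes_{k^{1/q}}\Omega .
\end{equation}
The same formulas hold for global sections.

(a) By \eqref{lam}, a composition series of $\Lambda$ gives an increasing filtration of $\pi^*F^e_*\om_X$ all of whose successive quotients are $F^e_*\bar\om$. The trace gives a surjection $\pi^*F^e_*\om_X\to\bar\om|_W$. The first step of the filtration on which this is nonzero yields the required map.

(b) Put $\fa=\fm_y\fm_z$ and $\gcal=\om_X\otimes L^{mq}$. The maximal ideals at $y$ and $z$ have reductions generated by $n$ elements. So \eqref{pig} gives $\fa^{nq+l_0}\subset\fa^{[q]}$, with $l_0$ independent of $q$. By Lemma \ref{jets}, for large $q$ the global sections of $\pi^*\gcal$ surject onto $\pi^*\gcal\otimes\ocal/\fa^{[q]}$. Equivalently, the global sections of $F^e_*\pi^*\gcal$ surject onto $(F^e_*\pi^*\gcal)\otimes\ocal/\fa$. By \eqref{lam}, this says that the $\Lambda$-linear map
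\[
H^0(\bX,\pi^*F^e_*\gcal)\to(\pi^*F^e_*\gcal)\otimes\ocal/\fa
\]
is surjective modulo the maximal ideal of $\Lambda$. That ideal is nilpotent, so the map is surjective. Now compose with the surjection $\pi^*F^e_*\gcal\to\bar\om\otimes L^m$ given by the trace.
\end{proof}

\begin{proposition}\label{adj}
Let $m\geq1$, and let $W$ be an irreducible component of the common zero set of a space of sections of $M=\bar\om\otimes L^m$, with its reduced structure. Put $c=n(m+1)+2$. Then, for all large $e$, there is a nonzero $\ocal_W$-linear map $F^e_*\ocal_W\to L^c|_W$.
\end{proposition}

\begin{proof}
Let $(R,\fm)=\ocal_{\bX,W}$ and $r=\dim R\leq n$. General members $f_1,\dots,f_r$ of the given space form a system of parameters of $R$. Fix $\lambda$ with $\fm^\lambda\subset(f_1,\dots,f_r)$. Fix also sections $g_1,\dots,g_l$ of some $L^b$ which generate the ideal $I_W$.

Let $\psi:F^e_*\bar\om\to\bar\om|_W$ be as in Proposition \ref{bc}(a). A map to $\bar\om|_W$ is zero if and only if it is zero at the generic point of $W$. Working at that point, set
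\[
\fc=\{h\in R:\ \psi(F^e_*(h\bar\om))=0\}.
\]
This is a proper ideal containing $\fm^{[q]}$. Let $h_1$ be a monomial in $f_1,\dots,f_r$ of largest degree $i$ outside $\fc$. Then $i\leq r(q-1)$ and $\fm^\lambda h_1\subset\fc$. Let $h_2$ be a monomial in $g_1,\dots,g_l$ of largest degree $j$ such that $h=h_1h_2\notin\fc$. Then $j<\lambda$ and $\fm h\subset\fc$. So multiplication by $h$, followed by $\psi$, induces a nonzero map
\[
F^e_*\bigl((\bar\om\otimes M^{-i}\otimes L^{-bj})|_W\bigr)\to\bar\om|_W .
\]
Tensoring with $\bar\om^{-1}\otimes L^c$, we get a nonzero map $F^e_*(P|_W)\to L^c|_W$, where
\[
P=(L\otimes\bar\om^{-1})^{q-1+i}\otimes L^{cq-(q-1)-i(m+1)-bj}.
\]
The exponents of the two ample line bundles here are at least $q-1$ and $q-b\lambda$. So $P$ is globally generated for large $q$. Composing with a nonzero section of $P|_W$ gives the required map.
\end{proof}

\proofof{Theorem \ref{va}}
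(a) Let $\Sigma_m\subset\bX$ be the complement of the open set on which $|\bar\om\otimes L^m|$ defines a quasi-finite morphism. Suppose that $m\geq\gamma(n)$ and $m'\geq3n^2m$. Put $M=\bar\om\otimes L^m$ and $c=n(m+1)+2$, so that $c\geq\gamma(n)$ and $m'>2nc$. By Proposition \ref{bc}(b) with $y=z$,
\begin{equation}\label{out}
\eps(L;y)\geq1/c\ \Longrightarrow\ y\notin\Sigma_{m'}.
\end{equation}
Moreover, if a section of $M$ vanishes at a point $x$ of a curve $C$ but not on all of $C$, then
\begin{equation}\label{curve}
\mult_xC\leq (M\cdot C)\leq(m+1)\deg_LC .
\end{equation}
If $x\notin\Sigma_m$, this applies to every curve through $x$. Hence $\Sigma_{m'}\subset\Sigma_m$.

We show that no irreducible component $V$ of $\Sigma_m$ lies in $\Sigma_{m'}$. Choose a closed point $y\in V$ on no other component. Let $B$ be the common zero set of the sections of $M$ vanishing at $y$, and let $W$ be an irreducible component of $B$ through $y$. If $\dim W>0$, then $W$ either lies in the base locus of $|M|$ or is contracted to a point by $|M|$. So $W\subset\Sigma_m$ in all cases, and hence $W\subset V$. Let $x$ be a very general point of $W$. A curve through $x$ which is not in $W$ is not in $B$, so it satisfies \eqref{curve}. A curve $C\subset W$ through $x$ satisfies $\mult_xC\leq c\deg_LC$, by Propositions \ref{adj} and \ref{generic}. Thus $\eps(L;x)\geq1/c$ on $\bX$, and $x\notin\Sigma_{m'}$ by \eqref{out}.

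It follows that $\dim\Sigma_{m'}<\dim\Sigma_m$ whenever $\Sigma_m\neq\emptyset$. Hence $\Sigma_m=\emptyset$ for $m=(3n^2)^{n+1}\gamma(n)$. For this $m$, \eqref{curve} gives $\eps(L;x)\geq1/(m+1)$ at every point. By Proposition \ref{bc}(b), $\bar\om\otimes L^{m'}$ separates points and tangent vectors for all $m'\geq3n^2m=m(n)$. Very ampleness descends from $\Omega$ to $k$.

(b) Embed $X\subset\PP^N_k$ by $H=\om_X\otimes L^{m(n)}$, with ideal $I$. As $X$ is regular, $I/I^2$ is locally free of rank $N-n$. The exterior product gives a map
\[
\Omega^n_{\PP^N/k}|_X\to\om_{\PP^N}\otimes\det(I/I^2)^{-1}=\om_X ,
\]
which is surjective exactly on the smooth locus, by the Jacobian criterion. Since $\Omega^n_{\PP^N/k}(n+1)$ is globally generated, the nonsmooth locus $S$ is the common zero set of some sections of $J=\om_X\otimes H^{n+1}$. Both $L^{a(n)}\otimes J^{-1}$ and $L^{a(n)}\otimes H^{-1}$ are ample.

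Let $V\subset X$ be a subvariety of positive dimension meeting $S$. If $V\not\subset S$, cut it by one of these sections of $J$ which is nonzero on $V$. If $V\subset S$, cut it by a section of $H$ which is nonzero on $V$. In either case some component $V'$ of the resulting divisor meets $S$, and $\deg_LV'\leq a(n)\deg_LV$. So, if $S\neq\emptyset$, starting from $X$ we reach a closed point $x\in S$ with
\[
[k(x):k]\leq a(n)^n\deg_LX<p .
\]
Then $k(x)/k$ is separable. But a regular closed point with separable residue field is a smooth point. This contradiction proves (b).\hfill$\square$

\section{Proof of Theorems \ref{main} and \ref{vol}}

In this section $X$ is a regular Fano variety, $L=\om_X^{-1}$ and $m=m(n)$. By Theorem \ref{va}, $L^m$ is very ample. We now put $\bX=X\times_k\bar k$, and let $Y$ be the normalization of $\bX_{\red}$. If $k^s$ is the separable closure of $k$, then $X^s=X\times_kk^s$ is regular and connected. So $\bX$ is irreducible, and $Y$ is the normalization of $X^s$ in a purely inseparable extension of its function field. Thus $Y\to\bX\to X^s$ are universal homeomorphisms, and we identify the points of these three schemes.

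\begin{proposition}\label{chain}
Any two closed points of $\bX$ are joined by a chain of at most $\nu=(n+1)2^n$ integral curves $C\subset\bX$ with $\deg_LC\leq n+1$.
\end{proposition}

\begin{proof}
Spread $X$ out to a flat projective morphism of smooth $\mathbb{F}_p$-varieties with affine base, and extend scalars to $\bar k$. This exhibits $\bX$ as a closed fibre of a morphism $\xcal\to B$, where $\xcal$ is smooth over $\bar k$, $B$ is affine and $\om_{\xcal}^{-1}|_{\bX}\simeq L$. Put $n'=\dim\xcal$. Let $C$ be a smooth projective curve of genus $g$, let $c\in C$, and let $f:C\to\bX$ be a morphism. By Mori's estimate [Ko2, II.1.7], the space of morphisms $C\to\xcal$ sending $c$ to $f(c)$ has dimension at least
\begin{equation}\label{mori}
\deg f^*L-n'g
\end{equation}
at $f$. All these morphisms have image in $\bX$, since $B$ is affine.

Call two points \emph{equivalent} if they are joined by a chain of curves of degree at most $n+1$. We first show that any two points of a rational curve are equivalent. Suppose the curve has degree at least $n+2$, and let $f:\PP^1\to\bX$ be its normalization. Evaluation at a second point maps the above space of morphisms into $\bX$, which has dimension $n$. So, by \eqref{mori}, $f$ moves in a family of dimension at least $2$ with the images of two given points fixed. By bend-and-break [D, Proposition 3.2], these two points lie on a connected union of rational curves of smaller degree. The assertion follows by induction on the degree.

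We use the following form of the quotient theorem [Ko2, Theorem IV.4.16]. Given a proper algebraic family of connected closed subsets of a normal projective variety $Y$ of dimension $n$, there are a dense open subset $Y^0$ and a proper morphism $Y^0\to Z$ whose fibres are classes of the equivalence relation generated by the family. Moreover, two points of a fibre are joined by a chain of at most $2^n-1$ members. Apply this to the inverse images in $Y$ of the connected effective $1$-cycles of degree at most $n+1$ on $\bX_{\red}$. Each member has at most $n+1$ components. If $Z$ is a point, then $Y^0=Y$ and we are done. Assume that $\dim Z>0$.

Shrink $Z$ so that it embeds in an affine space $\mathbb{A}^N$, and let $X^0\subset\bX_{\red}$ be the open set corresponding to $Y^0$. Since $Y\to\bX_{\red}$ is a finite universal homeomorphism, the $q$-th powers of the coordinates are regular on $X^0$ for large $q$. They give a nonconstant morphism $\rho:X^0\to\mathbb{A}^N$ whose nonempty fibres are equivalence classes. Locally on $X^0$, the map $\rho$ is given by ratios of sections of a power of $L$. By quasi-compactness there is therefore a positive integer $b$ such that
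\[
\deg(\rho\circ f)\leq b\deg f^*L
\]
for every $f:C\to\bX$ meeting $X^0$. Here $\rho\circ f$ is regarded as a morphism $C\to\PP^N$.

Choose $f_0:C\to\bX$ and $c\in C$ with $f_0(c)\in X^0$ and $\rho\circ f_0$ nonconstant. Composing with a power of the $\bar k$-linear Frobenius morphism, which does not change the genus $g$, we may assume that $\deg(\rho\circ f_0)>bn'g$. Among all $f:C\to\bX$ with $f(c)\in X^0$ and $\rho\circ f=\rho\circ f_0$, take one with $\deg f^*L$ least. By \eqref{mori}, $f$ belongs to a nonconstant family of morphisms which fix $f(c)$, parametrized by a smooth curve $T$. Let $\bar T$ be the smooth completion of $T$. Resolve the evaluation map by a sequence of point blow-ups $S\to C\times\bar T$, obtaining a morphism $\sigma:S\to\bX$.

The fibre of $S\to C$ over $c$ is connected. It consists of rational curves and one curve which $\sigma$ contracts to $f(c)$. So $\sigma$ maps it into the class of $f(c)$, which lies in $X^0$. By properness, the fibres of $S\to C$ over a neighbourhood of $c$ are also mapped into $X^0$. As they are proper and connected, $\rho\circ\sigma$ is constant on each of them.

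By the rigidity lemma, the evaluation map is undefined at some point $(c,t_0)$. Let $f':C\to\bX$ be the restriction of $\sigma$ to the strict transform of $C\times\{t_0\}$. Some exceptional curve over $(c,t_0)$ is not contracted by $\sigma$, so $\deg f'^*L<\deg f^*L$. By the previous paragraph, $f'(c)\in X^0$ and $\rho\circ f'=\rho\circ f$. This contradicts the choice of $f$.
\end{proof}

The curves of such a chain may lie in the singular locus of $\bX$. For this reason, in the next proposition we measure orders of vanishing in the regular local rings of $X^s$. Put $\beta=(n+1)(nm+2)$.

\begin{proposition}\label{prop}
Let $y,z$ be closed points of an integral curve $C\subset\bX$ with $\deg_LC\leq n+1$. Let $j,\lambda$ be positive integers and $s\in H^0(X^s,L^j)$. If $\ord_ys\geq\beta\lambda j$, then $\ord_zs\geq\lambda j$.
\end{proposition}

\begin{proof}
The Frobenius morphism of $X^s$ is finite, so we have the trace maps $T^e$ on $X^s$. Take $q$ large and $l=\lceil q/(\lambda j)\rceil$, so that $lj<q+j$. Multiplication by $s^l$, followed by $T^e$, gives a map
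\[
F^e_*\bigl(\om_{X^s}\otimes L^{(nm+2)q-lj}\bigr)\to\om_{X^s}\otimes L^{nm+2}=L^{nm+1}.
\]
Write its image as $\fj\otimes L^{nm+1}$. By the projection formula and Serre vanishing, the source is $0$-regular with respect to $L^m$. So $\fj\otimes L^{nm+1}$ is globally generated. Since $s^l\in\fm_y^{\beta q}$, \eqref{pig} and \eqref{fed} give $\fj\subset\fm_y^{\beta-n+1}$. But
\[
\beta-n+1>(nm+1)\deg_LC ,
\]
so every global section of $\fj\otimes L^{nm+1}$ vanishes on $C$. Hence $\fj\subset\fm_z$. By \eqref{fed}, $s^l\in\fm_z^{[q]}$, and so $l\ord_zs\geq q$. Now let $q\to\infty$.
\end{proof}

\proofof{Theorem \ref{vol}}
Let $\ell$ be the length of $\ocal_{\bX}$ at its generic point, so that $\deg_LX=\ell\deg_L\bX_{\red}$. We first find a closed point $x\in X^s$ of degree at most $\ell$ over $k^s$. Rational functions on $X^s$ generate the function field of $\bX_{\red}$ over $\bar k$. So there are regular functions $t_1,\dots,t_n$ on a nonempty open subset of $X^s$ which are \'etale coordinates on the corresponding open subset of $\bX_{\red}$. Since $k^s$ is infinite, after subtracting constants we may assume that they have a common zero $x$. The ring $\ocal_{\bX,x}=\ocal_{X^s,x}\otimes_{k^s}\bar k$ is Cohen--Macaulay. By the associativity formula for multiplicities, $(t_1,\dots,t_n)$ has colength $\ell$ in it. Hence $x$ has degree at most $\ell$.

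By Propositions \ref{chain} and \ref{prop}, a section $s\in H^0(X^s,L^j)$ with $\ord_xs\geq\beta^\nu j$ vanishes at every closed point, and so is zero. Therefore
\[
h^0(X^s,L^j)\leq\ell\binom{\beta^\nu j+n-1}{n}.
\]
Letting $j\to\infty$, we obtain $\deg_L\bX_{\red}\leq v(n)$, where $v(n)=\beta^{n\nu}$. If $\bX$ is reduced, then $|L^m|$ embeds it as a nondegenerate variety of degree at most $m^nv(n)$ in some $\PP^N$, and this forces $N<m^nv(n)+n$.\hfill$\square$

\proofof{Theorem \ref{main}}
Put $p(n)=a(n)^nv(n)$, and let $p>p(n)$. We use the base change formula of Patakfalvi--Waldron and Tanaka ([PW, Theorem 1.1], [T1, Theorem 3.16]; see also [JW]). It states that if $X$ is normal and proper with $H^0(X,\ocal_X)=k$, and $\bX$ is not normal, then the pullback of $K_X$ to $Y$ is linearly equivalent to $K_Y+(p-1)D$, for a nonzero effective integral Weil divisor $D$.

Suppose that $\bX$ is not normal. A general linear projection of $\bX_{\red}$, embedded by $L^m$, gives a finite separable morphism $Y\to\PP^n$. Its ramification divisor is effective and, in additive notation, is linearly equivalent to
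\[
K_Y+(n+1)mL\sim\bigl((n+1)m-1\bigr)L-(p-1)D .
\]
Taking degrees and using Theorem \ref{vol}, we get $p-1\leq(n+1)m\,v(n)$, contrary to $p>p(n)$. So $\bX$ is normal, and in particular $\deg_LX\leq v(n)$. By Theorem \ref{va}(b), $X$ is smooth. The assertion about $f:\xcal\to B$ follows by applying this to the generic fibre.\hfill$\square$

\begin{remark}\label{history}
A regular Fano curve is a conic, and is smooth if $p>2$. The singularities of general fibres of del Pezzo fibrations were considered by Koll\'ar [Ko1]. Smoothness for $n=2$ and $p\geq11$ is proved by Patakfalvi--Waldron [PW] for Mori fibre spaces of threefolds, and by Bernasconi--Tanaka [BT] over arbitrary fields. Tanaka [T2] showed that $\om_X^{-12}$ is very ample on a regular del Pezzo surface, and that the geometrically integral ones are bounded. He also showed [T3] that regular del Pezzo surfaces are unbounded in general, so the last assertion of Theorem \ref{vol} needs its hypothesis.

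Theorem \ref{va}(b) is a higher-dimensional form of Tate's theorem [Ta] that a geometrically integral regular curve of arithmetic genus $g$ is smooth if $p>2g+1$ and $p>2$. For smooth surfaces, Theorem \ref{va}(a) with much better constants follows from Di Cerbo--Fanelli [DF], and the hypothesis on $L\otimes\om_X^{-1}$ cannot be omitted by [GZZ]. For perfect $k$, Theorem \ref{vol} reduces to the boundedness of smooth Fano varieties (cf. [To, Section 6]). Our constants are surely far from optimal.
\end{remark}

\begin{remark}
Several of the methods above are adapted from earlier work. Proposition \ref{bc}(b) is due to Musta\c{t}\u{a}--Schwede [MS] for smooth varieties (see also [Mu]). The choice of a common component of two base loci in Proposition \ref{generic} follows Ein--K\"uchle--Lazarsfeld [EKL], and the count which ends that proof is akin to the lower bounds for Hilbert functions in [CP]. Proposition \ref{adj} is a variant of $F$-adjunction [S]. Proposition \ref{chain} carries the argument of Campana [C] and Koll\'ar--Miyaoka--Mori [KMM] over to singular fibres. Propagating multiplicities along chains goes back to Nadel [N], and the use of Castelnuovo--Mumford regularity in Proposition \ref{prop} to Keeler [Ke].
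\end{remark}

\end{document}
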